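\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{hyperref}
\newtheorem{iTheorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{cor}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[Theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\tor}{\mathfrak t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
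\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sN}{\mathscr N}
\newcommand{\sM}{\mathscr M}
\newcommand{\sL}{\mathscr L}
\newcommand{\sK}{\mathscr K}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\d}{\mathrm d}

\begin{document}

\title[K-stability of cones and extremal Sasaki metrics]{Uniform K-stability of affine cones and existence of extremal Sasaki metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

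\begin{abstract}
We prove the uniform Yau--Tian--Donaldson correspondence for all compact Sasaki manifolds: a compatible extremal Sasaki structure exists if and only if the polarized affine cone is uniformly K-stable relative to a maximal torus, with respect to the Donaldson--Futaki invariant of Collins--Sz\'ekelyhidi. The Reeb vector field may be irregular, and the Reeb cone need not contain a regular element. More precisely, we show that the coercivity threshold of the relative Mabuchi energy always equals the stability threshold of the cone. As a byproduct, we remove the regularity, smoothness and reducedness hypotheses from the K-stability theorem of Apostolov--Calderbank--Legendre.
\end{abstract}

\maketitle

\section*{Introduction}

Calabi's problem of finding an extremal K\"ahler metric in a given class has a Sasaki counterpart, formulated in \cite{BGS}. One fixes a compact manifold $N$, a Reeb vector field $K$ and a transversal holomorphic structure $J^K$, and asks for a compatible Sasaki structure whose transversal K\"ahler metric is extremal or, more restrictively, of constant scalar curvature (CSC). If $K$ is \emph{regular}, that is, generates a free circle action, this is Calabi's problem on a polarized manifold. If $K$ is \emph{quasiregular} the quotient is an orbifold, and if $K$ is \emph{irregular} there is no Hausdorff quotient.

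In all three cases $N$ is the link of a normal affine cone $\widehat V$. Collins and Sz\'ekelyhidi \cite{CSz} defined K-stability for the pair $(\widehat V,K)$ and proved that CSC structures exist only on K-semistable cones. Boyer and van Coevering \cite{BV} did the same for extremal structures. For Sasaki--Einstein metrics, existence is equivalent to K-stability by \cite{CSz2}.

Apostolov, Calderbank and Legendre \cite{ACL} studied the general problem under the hypothesis that the Reeb cone of a maximal torus contains a \emph{regular} vector field. The equation then becomes a weighted extremal equation \cite{AC,Lah} on a smooth projective variety. Their main theorem says that, if an extremal Sasaki structure exists, the relative weighted Futaki invariant is positive on every equivariant test configuration of this variety which is smooth, has reduced central fibre and is not a product. A uniform lower bound was obtained in \cite{AJL}.

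Much has happened since. After the work of Chen--Cheng \cite{CC}, Li \cite{Li}, Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ1}, Trusiani \cite{Tr} proved the uniform Yau--Tian--Donaldson conjecture for smooth polarized varieties, allowing log-concave weights. Jubert and Pan \cite{JP} removed log-concavity, and deduced that \emph{when a regular Reeb field exists}, extremal Sasaki structures are characterized by uniform weighted K-stability of the regular quotient. This is the closest result to ours. On klt varieties, Fang, Han and Xia \cite[Appendix A]{FHX} identify weighted uniform K-stability with coercivity, and obtain existence for log-concave weights and singularities of Fano type. However, the Sasaki weights are log-convex, and a quasiregular quotient in general carries a branch divisor.

\subsection*{A Yau--Tian--Donaldson correspondence}
The purpose of this paper is to treat an arbitrary compact Sasaki manifold, with a stability condition on the cone itself. Let $\T$ be a maximal compact torus of automorphisms of $(\widehat V,K)$. A \emph{test configuration} will mean a $\T$-equivariant test configuration $\sV$ in the sense of \cite{CSz} whose total space is normal. Its relative Donaldson--Futaki invariant $\DF(\sV)$ and reduced norm $\|\sV\|$ are read off from the weights of the central fibre (Definition~\ref{d:DF}).

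\begin{iTheorem}[see Theorem~\ref{t:YTD}]\label{i:1}
Let $(N,K,J^K)$ be any compact transversal holomorphic manifold of Sasaki type. It admits a compatible extremal Sasaki structure if and only if there is $\delta>0$ such that
\[
\DF(\sV)\ge\delta\,\|\sV\|
\]
for every test configuration $\sV$ of $(\widehat V,K)$. It admits a compatible CSC structure if and only if the same holds with the invariant of \cite{CSz} in place of $\DF$.
\end{iTheorem}

For quasiregular $K$, this gives a uniform correspondence for the polarized orbifolds of Ross--Thomas \cite{RT}. Liu's counterexample \cite{Liu} shows that the uniform bound cannot be weakened to strict positivity, even for regular $K$ (Remark~\ref{r:Liu}). The main theorem of \cite{ACL} is a special case of the following consequence.

\begin{iTheorem}[see Corollary~\ref{c:poly}]\label{i:2}
If $(N,K,J^K)$ admits a compatible extremal Sasaki structure, then $\DF(\sV)>0$ for every test configuration which is not a product.
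\end{iTheorem}

\subsection*{Stability thresholds}
Both statements come from an identity which holds whether or not the cone is stable. Let $\bM$ be the relative Mabuchi energy and $\bJ_\T$ the reduced $J$-functional (see \S\ref{ss:energy}), and put
\[
\delta^\an=\sup\{\delta\in\R: \bM-\delta\bJ_\T\text{ is bounded below}\},\qquad
\delta^\alg=\inf_{\|\sV\|>0}\frac{\DF(\sV)}{\|\sV\|}.
\]

\begin{iTheorem}[see Theorem~\ref{t:threshold}]\label{i:3}
For every compact Sasaki manifold, $\delta^\an=\delta^\alg$.
\end{iTheorem}

\subsection*{Adjoint test configurations}
We follow the variational scheme of Berman--Boucksom--Jonsson \cite{BBJ}. There is a ray along which $\bM$ grows with slope at most $\delta^\an$, and Demailly's method approximates it by an ideal on $V\times\C$, where $V$ is the smooth part of the cone. As in \cite{Li}, the entropy of the ray controls the error. The difficulty is to find an approximating test configuration whose own entropy is not much larger.

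For this we add to the divisor of the ideal a small multiple of the log discrepancy divisor. The idea of this deformation is taken from Darvas--Zhang \cite{DZ1,DZ2}, who view it as a non-Archimedean Aubin--Yau equation and trace the resulting envelope back to Xia. Our main step, Proposition~\ref{p:adjoint}, adds two observations. First, if the ideal is also scaled down slightly, the resulting filtration is an adjoint ring. It is therefore finitely generated by \cite{BCHM}, and defines a genuine test configuration. (Adjoint divisors were used to modify test configurations by Li--Xu \cite{LX}.) Second, the Jacobians of its generators, suitably multiplied, lie in the filtration again, and this bounds the Monge--Amp\`ere measure pointwise. The bound survives the approximation of $K$ by a quasiregular field, so all the analysis can be done on the smooth cone.

We use neither weighted metrics, nor non-Archimedean pluripotential theory, nor the special Fujita approximations of \cite{Tr}. The deep results which we quote are \cite{BCHM} and the Sasaki versions, due to He and He--Li, of the Darvas and Chen--Cheng theories (Theorem~\ref{t:HL}).

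\section{Preliminaries on cones and energy functionals}

\subsection{Polarized complex cones}\label{ss:cones}
We use the conventions of \cite[\S\S1--2]{ACL}. Let $(N,K,J^K)$ be compact, connected, of Sasaki type and of dimension $2m+1\ge3$. Let $(V,J,K)$ be the polarized complex cone of a compatible Sasaki structure, and $\T$ a maximal compact torus in $\mathrm{Aut}(V,J)^K$ whose Lie algebra $\tor$ contains $K$. For $Z\in\tor$, let $e^Z$ be the time one flow of $-JZ$. A holomorphic tensor $f$ on $V$ has \emph{weight} $\alpha\in\tor^*$ if $(e^Z)^*f=e^{\alpha(Z)}f$ for all $Z$; its \emph{$Z$-degree} is then $\alpha(Z)$.

Let $R_\alpha$ be the space of holomorphic functions of weight $\alpha$. Then $R=\bigoplus_\alpha R_\alpha$ is a finitely generated normal domain with $R_0=\C$, and $\widehat V=\mathrm{Spec}\,R=V\cup\{0\}$. The Reeb cone $\tor_+\ni K$ consists of the vectors on which all nonzero weights of $R$ are positive. We write $\sK$ for canonical bundles, and fix once and for all:
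\begin{itemize}
\item nonzero generators $x_q\in R_{\chi_q}$ of $R$, with $\chi_q\ne0$;
\item finitely many sections $\zeta_l$, of weights $\gamma_l$, which generate $\sK_V^{-1}$ (they exist because $V$ is quasi-affine), and a positive integer $c\ge\max_l\gamma_l(K)$.
\end{itemize}

Let $\rho_0$ be the logarithm of a $\T$-invariant cone potential, and identify $N$ with both $\{\rho_0=0\}$ and $V/e^{\R K}$. Put $\eta_0=\d^c\rho_0$ and $\omega_0=\d\eta_0$, where $\d\d^c=2i\partial\bar\partial$. Let $\cH$ be the space of smooth $\T$-invariant functions $\ph$ on $N$ for which $\omega_\ph=\omega_0+\d\d^c\ph$ is transversally positive, and put $\eta_\ph=\eta_0+\d^c\ph$. For a basic $2m$-form $\beta$ we abbreviate
\[
\int\beta:=\frac1{\Vol}\int_N\eta_0\wedge\beta,\qquad \Vol=\int_N\eta_0\wedge\omega_0^m .
\]
The space $\tor$ acts on $\cH$ by $\rho_0+Z\cdot\ph=(\rho_0+\ph)\circ e^Z$. This action preserves order, and $K$ acts by adding constants.

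The extremal field $K_\ext\in\tor$ is defined by requiring $\Scal(\omega_\ph)-\eta_\ph(K_\ext)$ to be $L^2(\omega_\ph^m)$-orthogonal to $\eta_\ph(\tor)$; it does not depend on $\ph$. We call $\ph\in\cH$ \emph{extremal} if this function vanishes. A compatible extremal Sasaki structure exists if and only if $\cH$ contains an extremal potential, see \cite[Theorem 4.8]{BGS} and \cite[\S4]{ACL}.

\subsection{The relative Mabuchi energy}\label{ss:energy}
Let $\Ric_0$ be the transversal Ricci form of $\omega_0$. The functionals $\bE$, $\bE_\Ric$, $\bE_\ext$ vanish at $0$ and satisfy
\begin{align}
\bE(\psi)-\bE(\ph)&=\frac1{m+1}\sum_{j=0}^m\int(\psi-\ph)\,\omega_\psi^j\wedge\omega_\ph^{m-j},\label{e:E}\\
\bE_\Ric(\psi)-\bE_\Ric(\ph)&=\sum_{j=0}^{m-1}\int(\psi-\ph)\,\Ric_0\wedge\omega_\psi^j\wedge\omega_\ph^{m-1-j},\label{e:ERic}
\end{align}
and $(\d\bE_\ext)_\ph(\dot\ph)=\int\dot\ph\,\eta_\ph(K_\ext)\,\omega_\ph^m$. Integration by parts gives
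\begin{equation}\label{e:concave}
\int(\psi-\ph)\,\omega_\psi^m\le\bE(\psi)-\bE(\ph)\le\int(\psi-\ph)\,\omega_\ph^m .
\end{equation}
Since $\eta_\ph(K_\ext)$ is bounded independently of $\ph$, the functional $\bE_\ext$ is Lipschitz for the Darvas distance $d_1$, the length metric of the norms $\int|\dot\ph|\,\omega_\ph^m$. The entropy and the relative Mabuchi energy are
\[
\bH(\ph)=\int\log\frac{\omega_\ph^m}{\omega_0^m}\,\omega_\ph^m,\qquad \bM=\bH-2\bE_\Ric+\bE_\ext .
\]
The differential of $\bM$ is $-\int\dot\ph\,(\Scal(\omega_\ph)-\eta_\ph(K_\ext))\,\omega_\ph^m$, so $\bM$ is $\tor$-invariant. Finally, let
\[
\bJ(\ph)=\sup\ph-\bE(\ph),\qquad \bJ_\T(\ph)=\inf_{Z\in\tor}\bJ(Z\cdot\ph).
\]
Changing $\rho_0$ alters $\bM$ and $\bJ_\T$ by bounded amounts, and so does not affect $\delta^\an$.

\begin{Theorem}[\cite{HL,He1,He2,vC}]\label{t:HL}
Let $\cE$ be the $d_1$-completion of $\cH$.
\begin{enumerate}
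\item $\cE$ is a convex set of $\T$-invariant $\omega_0$-plurisubharmonic functions with zero Lelong numbers, and $d_1$-convergence implies $L^1$-convergence. The three energies extend continuously to $\cE$, where \eqref{e:E}--\eqref{e:concave} still hold. If $\ph\le\psi$, then $d_1(\ph,\psi)=\bE(\psi)-\bE(\ph)$.
\item The formula for $\bM$ defines its greatest lower semicontinuous extension to $\cE$. A $d_1$-bounded set on which $\bH$ is bounded is relatively compact.
\item Two points of $\cH$ are joined by a weak geodesic, the upper envelope of the plurisubharmonic paths with these boundary values. It is a $d_1$-geodesic in $\cE$, along which $\bE$ is affine and $\bM$ is convex.
\item The minimizers of $\bM$ on $\cE$ are exactly the extremal potentials in $\cH$.
\end{enumerate}
\end{Theorem}

The regularity statement in (iv) is \cite[Theorem 5.4]{He1} in the CSC case; for the extremal case see \cite{He2} and \cite[\S5]{HL}. These results are collected, for the same functional, in \cite[\S4]{ACL}. None of them requires a regular Reeb field.

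We record three elementary consequences. If $\sup\ph=0$, then $d_1(0,\ph)=\bJ(\ph)$, and \eqref{e:E} gives
\begin{equation}\label{e:bounds}
0\le-\int\ph\,\omega_\ph^j\wedge\omega_0^{m-j}\le(m+1)\bJ(\ph),\qquad |\bM(\ph)-\bH(\ph)|\le C\bJ(\ph).
\end{equation}
In particular $\delta^\an>-\infty$. Since $\bE(Z\cdot\ph)=\bE(\ph)+\int\eta_0(Z)\,\omega_0^m$, we have
\begin{equation}\label{e:Jmono}
\bJ_\T(\psi)\ge\bJ_\T(\ph)-\bigl(\bE(\psi)-\bE(\ph)\bigr)\quad\text{whenever }\psi\ge\ph .
\end{equation}
Lastly, Jensen's inequality gives, for $\omega_\ph^m$-integrable $f$,
\begin{equation}\label{e:Jensen}
\int f\,\omega_\ph^m\le\bH(\ph)+\log\int e^f\omega_0^m .
\end{equation}

\section{Test configurations and slopes}

\subsection{Relative K-stability of cones}
A \emph{test configuration} is given by a decreasing, exhaustive, multiplicative, $\T$-invariant filtration $(F^\lambda R)_{\lambda\in\Z}$, with $1\in F^0R\setminus F^1R$, whose Rees algebra $\cR=\bigoplus_\lambda\tau^{-\lambda}F^\lambda R$ is finitely generated and normal. Choose generators $z_\nu=\tau^{-\lambda_\nu}g_\nu$ of $\cR$ over $\C[\tau]$, with $0\ne g_\nu\in R_{\beta_\nu}$ and $\beta_\nu\neq0$. They embed $\sV=\mathrm{Spec}\,\cR$ in $\C^n\times\C$ as the flat degeneration of $\widehat V$ under a one-parameter subgroup, as in \cite{CSz}. The central fibre is $\sV_0=\mathrm{Spec}(\gr R)$. Let $Y$ be the generator of the circle acting with weight $\lambda_\nu$ on $z_\nu$. We call $\sV$ a \emph{product} if there is $Z\in\tor$ such that $\gr^\lambda R_\alpha=0$ unless $\lambda=\alpha(Z)$.

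For $\xi=X+yY$ near $K$ in $\tor\oplus\R Y$, the index character has an expansion
\[
\sum_{\alpha,\lambda}e^{-s(\alpha(X)+y\lambda)}\dim\gr^\lambda R_\alpha=\frac{m!\,a_0(\xi)}{s^{m+1}}+\frac{(m-1)!\,a_1(\xi)}{s^m}+O(s^{1-m}),
\]
which is smooth in $\xi$ \cite[\S4]{CSz}. Below, $a_0$, $a_1$ and their directional derivatives $\partial$ are evaluated at $K$.

\begin{defn}\label{d:DF}
The \emph{relative Donaldson--Futaki invariant} and \emph{reduced norm} of $\sV$ are
\begin{gather*}
\DF(\sV)=\frac{4\,\partial_Ya_1}{m\,a_0}+\frac{\partial_Y\partial_{K_\ext}a_0}{(m+1)(m+2)\,a_0},\\
\|\sV\|=\inf_{Z\in\tor}n_\sV(Z),\qquad n_\sV(Z)=\max_\nu\frac{\lambda_\nu+\beta_\nu(Z)}{\beta_\nu(K)}+\frac{\partial_{Y+Z}a_0}{(m+1)\,a_0}.
\end{gather*}
\end{defn}

The maximum does not depend on the generators, since it is the supremum of $(\lambda+\alpha(Z))/\alpha(K)$ over $\alpha\ne0$ with $F^\lambda R_\alpha\ne0$. If $K_\ext$ is replaced by $(4a_1/a_0)K$, then $\DF$ becomes $4/a_0$ times the invariant of \cite{CSz},
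\[
\DF^{\mathrm{CS}}(\sV)=\frac{\partial_Ya_1}m-\frac{a_1\,\partial_Ya_0}{(m+1)\,a_0}.
\]

Define $\rho$ on $\C^n\setminus\{0\}$ by $\sum_\nu|z_\nu|^2e^{-2\beta_\nu(K)\rho}=1$. Then $\eta=\d^c\rho$ is the weighted Sasaki structure of the unit sphere, on which
\begin{equation}\label{e:eta}
\eta(Y+Z)=\frac{\sum_\nu(\lambda_\nu+\beta_\nu(Z))|z_\nu|^2}{\sum_\nu\beta_\nu(K)|z_\nu|^2}.
\end{equation}
Let $S_\tau$ be the intersection of the cycle $\sV_\tau$ with the sphere. Then
\begin{equation}\label{e:vol}
(2\pi)^{m+1}m!\,a_0(\xi)=\int_{S_0}\eta(\xi)^{-m-1}\,\eta\wedge(\d\eta)^m .
\end{equation}
Indeed, for rational $\xi$ both sides compute the degree of a cycle in a weighted projective space, and both are continuous in $\xi$.

\begin{lemma}\label{l:norm}
The function $n_\sV$ descends to a nonnegative proper function on $\tor/\R K$. If $\sV_0$ is reduced and $\|\sV\|=0$, then $\sV$ is a product.
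\end{lemma}
\begin{proof}
Let $\kappa$ be the maximum occurring in $n_\sV(Z)$. By \eqref{e:eta} and \eqref{e:vol}, $n_\sV(Z)$ is the average over $S_0$ of $\kappa-\eta(Y+Z)\ge0$. Suppose that it vanishes and $\sV_0$ is reduced. Then $z_\nu=0$ in $\gr R$ unless $\lambda_\nu=\beta_\nu(\kappa K-Z)$, so $\gr^\lambda R_\alpha=0$ unless $\lambda=\alpha(\kappa K-Z)$, and $\sV$ is a product.

For the trivial filtration this argument shows that the corresponding function $n_0$ is positive off $\R K$. Being positively homogeneous, $n_0$ is proper on $\tor/\R K$. As $n_\sV-n_0$ is bounded, $n_\sV$ is proper too, and the infimum $\|\sV\|$ is attained.
\end{proof}

Throughout, $t=-\log|\tau|$. The restriction of $\rho$ to $\sV_\tau\setminus\{0\}\cong V$ is $\rho_0+\psi_t$ with $\psi_t\in\cH$. We call $(\psi_t)$ the \emph{ray of $\sV$}. On $N$ it satisfies
\begin{equation}\label{e:ray}
\psi_t=\max_\nu\frac{\log|g_\nu|+\lambda_\nu t}{\beta_\nu(K)}+O(1).
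\end{equation}

\subsection{Logarithmic volume forms}
We shall meet smooth $\T_\C\times\C^\times$-varieties $\sW$ with an equivariant function $\tau$, with the following properties. The complement of $\sW_0=\{\tau=0\}=\sum_Eb_EE$ is $V\times\C^\times$, the divisor $\sW_0$ has simple normal crossings, and $e^{\R K}$ acts freely and properly with quotient proper over $\C$. Put
\[
\sK^{\log}=\sK_{\sW/\C}+\sW_{0,\red}-\sW_0 .
\]
Hermitian metrics on this and similar bundles are taken invariant under $\T\times\Sph^1\times e^{\R K}$. A metric on $\sK^{\log}$ induces on each fibre $V\times\{\tau\}$, $\tau\ne0$, a volume form $e^{2h_t}\,\d\rho_0\wedge\eta_0\wedge\omega_0^m$, where $h_t$ is a function on $N$.

\begin{lemma}\label{l:log}
For $t\ge1$ we have $\int e^{2h_t}\omega_0^m\le Ct^{m+1}$. If $\psi_t\in\cH$ and $\rho_0+\psi_t$ extends smoothly to $\sW$, then $\omega_{\psi_t}^m\le Ce^{2h_t}\omega_0^m$.
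\end{lemma}
\begin{proof}
By invariance it suffices to work in finitely many charts, in which $\tau=y_0^{b_0}\cdots y_r^{b_r}$ with $r\le m+1$. There $\sK^{\log}$ is generated by the quotient of
\[
\frac{\d y_0}{y_0}\wedge\dots\wedge\frac{\d y_r}{y_r}\wedge\d y_{r+1}\wedge\dots\wedge\d y_{m+1}
\]
by $\d\tau/\tau$. In logarithmic polar coordinates, the mass of a fibre is bounded by a constant times the volume $O(t^r)$ of a simplex. For the second claim, the fibrewise restriction of a smooth $(m+1,m+1)$-form is dominated by this volume form, because $\d\tau/\tau$ has only logarithmic poles. Apply this to $\d\rho\wedge\d^c\rho\wedge(\d\d^c\rho)^m$ with $\rho=\rho_0+\psi_t$.
\end{proof}

\subsection{The slope formula}
For regular $K$ the next result is essentially due to Boucksom--Hisamoto--Jonsson \cite{BHJ}, whose treatment of the entropy we follow. Its last step extends to singular test configurations the comparison of the global Futaki invariant with $\DF^{\mathrm{CS}}$ in \cite[\S6]{ACL}.

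\begin{prop}\label{p:slope}
Along the ray of a test configuration $\sV$,
\[
\lim_{t\to\infty}\frac{\bJ_\T(\psi_t)}t=\|\sV\|,\qquad \lim_{t\to\infty}\frac{\bM(\psi_t)}t=\DF(\sV)-e(\sV),
\]
where $e(\sV)\ge0$, with equality if and only if $\sV_0$ is reduced.
\end{prop}
\begin{proof}
\emph{Step 1: the energies.} On $S_\tau$ we have $\dot\psi_t=\eta(Y)$, and $\sV_\tau\to\sV_0$ as currents. Differentiating \eqref{e:vol} in $\xi$, we find
\[
\frac{\d}{\d t}\bE(\psi_t)\to-\frac{\partial_Ya_0}{(m+1)a_0},\qquad
\frac{\d}{\d t}\bE_\ext(\psi_t)\to\frac{\partial_Y\partial_{K_\ext}a_0}{(m+1)(m+2)a_0}.
\]
Likewise $\int\eta_0(Z)\,\omega_0^m=-\partial_Za_0/((m+1)a_0)$. By \eqref{e:ray}, uniformly in $t$ and $Z$,
\[
\sup\,(Z\cdot\psi_t)=\max_\nu\frac{\lambda_\nu t+\beta_\nu(Z)}{\beta_\nu(K)}+O(1).
\]
Hence $\bJ((tZ)\cdot\psi_t)=t\,n_\sV(Z)+o(t)$ uniformly in $Z$, which gives the first limit.

\emph{Step 2: the entropy.} Remove $\{0\}\times\C$ from $\sV$ and glue in $V\times(\PP^1\setminus\{0\})$, to obtain a normal variety $\overline\sV\to\PP^1$. Let $\sW\to\overline\sV$ be an equivariant log resolution which is an isomorphism off the central fibre. Let $\bar\psi_t$ be a cutoff of $\psi_t$, equal to $\psi_t$ for $t\ge1$ and to $0$ for $t\le0$. Then $\bar\rho=\rho_0+\bar\psi_t$ is smooth on $\sW$, and $\sN=\{\bar\rho=0\}$ is compact. Put $\bar\eta=\d^c\bar\rho$ and $\Omega=\d\bar\eta$.

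Choose invariant metrics on $\sK_{\sW/\PP^1}$ and on the $\cO(E)$ such that the induced metric on $\sK^{\log}$ has $h_t=0$ for $t\le0$. The curvatures $\Theta$ of $\sK_{\sW/\PP^1}$ and $\Theta^{\log}$ of $\sK^{\log}$ are basic forms. Set
\[
G(t)=2\int h_t\,\omega_{\bar\psi_t}^m-2\bE_\Ric(\bar\psi_t).
\]
For $t\ge1$, the difference $\bH(\psi_t)-2\bE_\Ric(\psi_t)-G(t)$ is the entropy of $\omega_{\psi_t}^m$ relative to $e^{2h_t}\omega_0^m$. By Lemma~\ref{l:log} and Jensen's inequality, it lies between $-C-(m+1)\log t$ and $C$.

Off the central fibre we have $\Theta^{\log}=\d\d^ch-\Ric_0$ and
\[
\Ric_0\wedge\Omega^m=\d\d^c\Bigl(\bar\psi\,\Ric_0\wedge\sum_{j=0}^{m-1}\Omega^j\wedge\omega_0^{m-1-j}\Bigr).
\]
So $\d\d^cG$, as a form in $\tau$, is the fibre integral of $2\Theta^{\log}\wedge\Omega^m$. Integrating in $\tau$ and using the Poincar\'e--Lelong formula gives
\[
\lim_{t\to\infty}G'(t)=\frac1{\pi\Vol}\int_\sN\bar\eta\wedge\Theta^{\log}\wedge\Omega^m=\frac{I(K)}{\pi\Vol}-e(\sV),
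\]
where
\[
I(K)=\int_\sN\bar\eta\wedge\Theta\wedge\Omega^m,\qquad e(\sV)=\frac2{\Vol}\sum_E(b_E-1)\int_{E\cap\sN}\bar\eta\wedge\Omega^m .
\]
The last integral is positive if $E$ is not exceptional over $\overline\sV$, and zero otherwise. Since $\sV$ is normal, $e(\sV)=0$ if and only if $\sV_0$ is reduced.

\emph{Step 3: Riemann--Roch.} As $\Vol=(2\pi)^{m+1}m!\,a_0$, it remains to show that
\begin{equation}\label{e:I}
I(K)=2\,(2\pi)^{m+2}(m-1)!\,\partial_Ya_1 .
\end{equation}
For $K'$ near $K$, keep $\sN$ fixed and extend $\bar\rho$ and the metrics from $\sN$ by the flow of $-JK'$. This defines $I(K')$, continuously in $K'$. Both sides of \eqref{e:I} are homogeneous of degree $-m-1$ in $K$. So we may assume that $K$ is the primitive generator of a circle.

Then $\sM=\overline\sV/\C^\times_K$ is a normal projective variety. Functions of $K$-degree $k$ are the sections of $\lfloor k\sL\rfloor$, for a relatively ample $\Q$-divisor $\sL$. Let $\Delta=\sum_Q(1-1/r_Q)Q$, where $r_Q$ is the order of the generic stabilizer over the prime divisor $Q$; this is also the denominator of the coefficient of $Q$ in $\sL$. By Chern--Weil theory on the orbifold $\sW/\C^\times_K$ and the projection formula,
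\[
I(K)=(2\pi)^{m+2}(\sK_\sM+\Delta-\sK_{\PP^1})\cdot\sL^m .
\]
Let $d_k$ and $w_k$ be the dimension and total $Y$-weight of the degree $k$ part of $\gr R$. The direct image of $\cO(\lfloor k\sL\rfloor)$ on $\PP^1$ is a sum of line bundles $\cO(\lambda)$, one for each $Y$-weight $\lambda$. For large $k$, relative Serre vanishing and asymptotic Riemann--Roch on a normal variety give
\[
w_k+d_k=\chi(\sM,\lfloor k\sL\rfloor)=\frac{k^{m+1}\sL^{m+1}}{(m+1)!}-\frac{k^m}{m!}\bigl(\tfrac12\sK_\sM+\{k\sL\}\bigr)\cdot\sL^m+O(k^{m-1}).
\]
The fractional part $\{k\sL\}$ is periodic in $k$ with mean $\Delta/2$. Moreover $d_k=a_0k^m+O(k^{m-1})$ and $\sK_{\PP^1}\cdot\sL^m=-2\,m!\,a_0$. So the coefficient of $k^m$ in $w_k$ has mean value $-I(K)/(2\,(2\pi)^{m+2}m!)$.

On the other hand, $\sum_kw_ke^{-sk}$ is $-s^{-1}\partial_Y$ of the index character. Periodic coefficients of mean zero contribute no pole at $s=0$, so the same mean value equals $-\partial_Ya_1/m$. This proves \eqref{e:I}.
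\end{proof}

\begin{rem}\label{r:ext}
Since $\bM$ is $\tor$-invariant, $\DF$ vanishes on products. By \eqref{e:vol} the Hessian of $a_0$ on $\tor$ is positive definite, so this property determines $K_\ext$. Thus $\DF$ is a purely algebraic invariant. Also, $\DF^{\mathrm{CS}}$ vanishes on products if and only if $K_\ext\in\R K$, and then $\DF=(4/a_0)\DF^{\mathrm{CS}}$.
\end{rem}

\section{Adjoint test configurations}

The following proposition solves the Aubin--Yau equation $\omega_\psi^m=e^{2(\psi-u)/\eps}\omega_0^m$, up to small exponential errors, by the ray of a test configuration.

\begin{prop}\label{p:adjoint}
Let $f_i\in R_{\alpha_i}$ be finitely many nonzero functions without common zero on $V$, and let $j_i\ge0$ be integers. Let $\sigma,\eps>0$ be rational numbers with
\begin{equation}\label{e:room}
\sigma\alpha_i(K)+\eps c<1\quad\text{for all }i,
\end{equation}
and put $u_t=\sigma\max_i(\log|f_i|-j_it)$ on $N$. For any $\delta>0$ there are an integer $p\ge1$ and a test configuration with reduced central fibre and ray $(\tilde\psi_t)$, such that $\psi_t=\tilde\psi_{t/p}$ satisfies, for all large $t$,
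\begin{enumerate}
\item $\psi_t\ge u_t-\delta t$;
\item $\int e^{2(\psi_t-u_t)/\eps}\,\omega_0^m\le e^{\delta t}$;
\item $\omega_{\psi_t}^m\le e^{2(\psi_t-u_t)/\eps+\delta t}\,\omega_0^m$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{The filtration}
The ideal $(f_i\tau^{j_i})_i$ on $V\times\C$ is $\T_\C\times\C^\times$-invariant and trivial where $\tau\ne0$. Let $\mu\colon\sW\to V\times\C$ be an equivariant log resolution of this ideal and of $\tau$, obtained by blowing up centres over $\tau=0$. Write the pullback of the ideal as $\cO(-D)$, and set
\[
A=\sK_{\sW/V\times\C}+\sW_{0,\red}-\sW_0,\qquad B=\eps A-\sigma D .
\]
These divisors are supported on $\sW_0$, and we denote their coefficients by $D_E,A_E,B_E$. We have $A\ge0$, because $(V\times\C,V\times\{0\})$ is log canonical.

Let $X\in\tor_+$ be rational, and so close to $K$ that
\[
e_{il}:=\frac{1-\sigma\alpha_i(X)}\eps-\gamma_l(X)>0\quad\text{and}\quad\sigma\alpha_i(X)<1\qquad\text{for all }i,l .
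\]
This is possible by \eqref{e:room}. For $0\ne f\in R_\alpha$ define
\[
\ell(f)=\min_E\frac{\ord_Ef+\alpha(X)B_E}{b_E}.
\]
Choose $p$ such that all these fractions lie in $p^{-1}\Z$, and let $F^\lambda R_\alpha=\{f:p\,\ell(f)\ge\lambda\}$. We write the Rees algebra $\cR$ of this filtration with a parameter $\tilde\tau$ satisfying $\tilde\tau^p=\tau$.

\begin{lemma}\label{l:fg}
This filtration is a test configuration with reduced central fibre.
\end{lemma}
\begin{proof}
Each fraction defining $\ell$ is a $\T_\C$-invariant valuation plus a linear function of the weight, so it extends to a valuation of $R$. Hence $\cR$ is an intersection of $R[\tilde\tau^{\pm1}]$ with valuation rings, and is normal. Since $\ell(f^a)=a\ell(f)$, the ring $\gr R$ is reduced. It remains to prove finite generation.

Let $\C^\times_X\subset\T_\C$ be the subgroup in the direction of $X$. It acts properly on $\sW$ with finite stabilizers, and $\sY=\sW/\C^\times_X$ is normal and projective over $\C$. Invariant divisors and canonical bundles descend to $\Q$-line bundles on $\sY$, for which we keep the same names. Let $L$ be the $\Q$-line bundle such that sections of $kL$ are functions of $X$-degree $k$. For $a$ sufficiently divisible, the ring
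\[
\cR'=\bigoplus_{k\in a\N}H^0(\sY,k(L+B))
\]
is spanned by the $\tau^{-\lambda}f$ with $f\in R_\alpha$, $\alpha(X)\in a\N$ and $\lambda\le\ell(f)$. Every homogeneous element of $\cR$ has a power in $\cR'$. So $\cR$ lies in the integral closure of $\cR'$ in a finite field extension, and it suffices to show that $\cR'$ is finitely generated.

Put $P=\eps^{-1}(L-\sigma D)-\mu^*\sK_V$. For sufficiently divisible $a\ge2$, the bundle $aP$ is generated by the sections
\begin{equation}\label{e:sections}
\zeta_l^{\,a}\,(f_i\tau^{j_i})^{a\sigma/\eps}\,x_q^{\,ae_{il}/\chi_q(X)} .
\end{equation}
Let $P'$ be the divisor of a general linear combination of them, let $b=\max_Eb_E$, and put $\Gamma=\sW_{0,\red}-b^{-1}\sW_0+a^{-1}P'$. By Bertini's theorem $\Gamma$ has simple normal crossings, and its coefficients lie in $[0,1)$. Since $\sW_0$ is principal,
\[
\eps^{-1}(L+B)=P+\mu^*\sK_V+A\sim_\Q\sK_\sW+\Gamma .
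\]
Locally $\sY$ is a finite quotient of a smooth slice in $\sW$. So $\sK_\sW+\Gamma$ descends to $\sK_\sY+\Gamma_\sY$ for a klt pair $(\sY,\Gamma_\sY)$ with $\Gamma_\sY\ge0$ \cite[Proposition 5.20]{KM}. This divisor is ample on the general fibre, hence big over $\C$. By \cite[Theorem 1.2]{BCHM}, a klt pair which is projective over an affine variety, and whose log canonical $\Q$-divisor is relatively big, has a finitely generated log canonical ring. Thus $\cR'$ is finitely generated.
\end{proof}

\subsection{The estimates}
Choose generators $g_\nu\in R_{\beta_\nu}$ of the filtration and put $\ell_\nu=\ell(g_\nu)$. By \eqref{e:ray},
\[
\psi_t=\max_\nu\frac{\log|g_\nu|+\ell_\nu t}{\beta_\nu(K)}+O(1).
\]
For any nonzero $g\in R_\beta$, the function $\tilde\tau^{-p\ell(g)}g$ is regular on the test configuration, so it is bounded on $\{\rho=0,\ |\tilde\tau|\le1\}$. By homogeneity this means that, on $N$ and for $t\ge0$,
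\begin{equation}\label{e:basic}
\log|g|+\ell(g)t\le\beta(K)\psi_t+C .
\end{equation}

In this subsection, $o(1)$ denotes a quantity which is independent of $t$ and tends to $0$ as $X\to K$. The additive constants $C$ may depend on $X$. Note that $\beta(X)=(1+o(1))\beta(K)$ uniformly over all weights $\beta$ of $R$, since these are sums of the $\chi_q$.

\begin{proof}[Proof of Proposition~\ref{p:adjoint}]
(ii) Let $s_E$ be the canonical section of $\cO(E)$, and let $h_t$ be as in Lemma~\ref{l:log}. Since $\sK^{\log}=\mu^*\sK_V+A$, we have $h_t=-\sum A_E\log|s_E|+O(1)$. Also $u_t=\sigma\sum D_E\log|s_E|+O(1)$ and $t=-\sum b_E\log|s_E|+O(1)$. Therefore
\[
u_t+\eps h_t=-\sum_EB_E\log|s_E|+O(1),
\]
and both this function and $u_t$ are $O(t+1)$, independently of $X$. The inequalities $\ord_Eg_\nu-\ell_\nu b_E+\beta_\nu(X)B_E\ge0$ give
\[
\log|g_\nu|+\ell_\nu t\le\beta_\nu(X)(u_t+\eps h_t)+C .
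\]
Hence $\psi_t\le u_t+\eps h_t+o(1)t+C$. For $X$ close to $K$, (ii) follows from Lemma~\ref{l:log}.

(i) Let $g=f_i^ax_q^{a'}$, with positive integers $a,a'$ chosen so that $g$ has $X$-degree $a/\sigma$. Since $\ord_Ef_i\ge D_E-j_ib_E$ and $A_E\ge0$, we get $\ell(g)\ge-aj_i$. The $K$-degree of $g$ is $(1+o(1))a/\sigma$. At each point of $N$ some $|x_q|$ is bounded below, so \eqref{e:basic} yields $\psi_t\ge u_t-o(1)t-C$. This proves (i). Together with the upper bound above, it also shows that
\begin{equation}\label{e:linear}
|\psi_t|\le C_0t+C,\qquad\text{with $C_0$ independent of $X$.}
\end{equation}

(iii) For a set $I$ of $m+1$ indices, let $\d g_I=\bigwedge_{\nu\in I}\d g_\nu$, $\beta_I=\sum_{\nu\in I}\beta_\nu$ and $\ell_I=\sum_{\nu\in I}\ell_\nu$. Consider the Jacobians $W_{Il}=\langle\d g_I,\zeta_l\rangle\in R_{\beta_I+\gamma_l}$. Along the unit sphere of $\C^n$, the form $\d\rho\wedge\d^c\rho\wedge(\d\d^c\rho)^m$ is dominated by a multiple of $(\d\d^c|z|^2)^{m+1}$. Restricting to a fibre and using homogeneity, we obtain on $N$
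\begin{equation}\label{e:MA}
\omega_{\psi_t}^m\le C\sum_{I,l}|W_{Il}|^2\,e^{2\ell_It-2\beta_I(K)\psi_t}\,\omega_0^m .
\end{equation}

The form $\bigwedge_{\nu\in I}(\d g_\nu/g_\nu)\wedge\d\tau/\tau$ has at most a simple pole along $E$. A local generator of $\sK_V$, wedged with $\d\tau/\tau$, has order $A_E-1$ along $E$. Consequently
\[
\ord_EW_{Il}\ge\sum_{\nu\in I}\ord_Eg_\nu-A_E .
\]
Suppose that $W_{Il}\ne0$ and, with the exponents of \eqref{e:sections}, let
\[
g=W_{Il}^{\,a}\,f_i^{\,a\sigma/\eps}\,x_q^{\,ae_{il}/\chi_q(X)} .
\]
Its $X$-degree is $a(\beta_I(X)+1/\eps)$, and for each $E$
\begin{align*}
\frac1a\,\ord_Eg+\Bigl(\beta_I(X)+\frac1\eps\Bigr)B_E
&\ge\ell_Ib_E-A_E+\frac\sigma\eps(D_E-j_ib_E)+\frac{B_E}\eps\\
&=b_E\Bigl(\ell_I-\frac{\sigma j_i}\eps\Bigr).
\end{align*}
Thus $\ell(g)\ge a(\ell_I-\sigma j_i/\eps)$. The $K$-degree of $g$ is
\[
a\Bigl(\beta_I(K)+\gamma_l(K)+\frac\sigma\eps\alpha_i(K)+e_{il}\frac{\chi_q(K)}{\chi_q(X)}\Bigr)=a\Bigl(\beta_I(K)+\frac1\eps+o(1)\Bigr).
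\]
The error here does not involve the generators $g_\nu$. This is essential, since we have no control of their degrees as $X\to K$. Applying \eqref{e:basic} to $g$, maximizing over $i$ and $q$, and using \eqref{e:linear}, we get
\[
\log|W_{Il}|+\ell_It-\beta_I(K)\psi_t\le\frac{\psi_t-u_t}\eps+o(1)t+C .
\]
With \eqref{e:MA}, this proves (iii) for $X$ close to $K$.
\end{proof}

\section{Coercivity versus K-stability}

\subsection{A destabilizing ray}
The first lemma is a standard compactness argument, cf.~\cite{BBJ,DaRu}. Let $\D$ be the unit disc.

\begin{lemma}\label{l:ray}
Suppose that $\delta\in\R$ and $\delta\ge\delta^\an$. There is a path $(\ph_t)_{t\ge0}$ in $\cE$ with
\[
\sup\ph_t=0,\quad \bE(\ph_t)=-t,\quad \bJ_\T(\ph_t)\ge t-1,\quad \bM(\ph_t)\le\delta t,\quad \bH(\ph_t)\le Ct .
\]
Moreover, there is a $\T\times\Sph^1$-invariant function $\Phi\le0$ on $N\times\D$ such that $\rho_0+\Phi$ is plurisubharmonic on $V\times\D$ and $\Phi(\cdot,e^{-t})=\ph_t$ for almost every $t$.
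\end{lemma}
\begin{proof}
Choose $\ph^j\in\cH$ with $\bM(\ph^j)\le(\delta+1/j)\bJ_\T(\ph^j)-j$. Acting by $\tor$, arrange that $\sup\ph^j=0$ and $t_j:=\bJ(\ph^j)\le\bJ_\T(\ph^j)+1$. By \eqref{e:bounds}, $t_j\to\infty$. Let $(\ph^j_t)_{0\le t\le t_j}$ be the weak geodesic from $0$ to $\ph^j$; it has unit speed.

The envelope property and convexity in $t$ give $\ph^j\le\ph^j_t\le0$. So $\sup\ph_t^j=0$, and $\bE(\ph^j_t)=-t$. By \eqref{e:Jmono}, $\bJ_\T(\ph_t^j)\ge t-1$. For large $j$, convexity gives $\bM(\ph_t^j)\le(\delta+1/j)t$, and then $\bH(\ph^j_t)\le Ct$ by \eqref{e:bounds}.

By Theorem~\ref{t:HL}(ii) and the Arzel\`a--Ascoli theorem, a subsequence converges to a path $(\ph_t)$. The stated properties pass to the limit, because $\bM$ is lower semicontinuous while $\bE$ and each $\sup(Z\cdot\ph)$ are continuous (the latter by Hartogs' lemma). The plurisubharmonic functions $\rho_0+\ph^j_{-\log|\tau|}$ converge in $L^1_{\mathrm{loc}}$ on $V\times(\D\setminus\{0\})$. Their limit is at most $\rho_0$, so it extends across $\tau=0$, and this defines $\Phi$.
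\end{proof}

\subsection{Approximation by ideals}
We next adapt Demailly's approximation to the cone. The $L^2$ theorems used in the proof can be found in \cite{Dem}.

\begin{lemma}\label{l:Dem}
There is an integer $c_0\ge0$, depending only on the choices in \S\ref{ss:cones}, with the following property. Let $(\ph_t)$ be as in Lemma~\ref{l:ray} and let $k\ge1$. There are finitely many nonzero $f_i\in R_{\alpha_i}$ without common zero on $V$, with $\alpha_i(K)\le k+c_0$, and integers $j_i\ge0$, such that $v_t=\max_i(\log|f_i|-j_it)$ satisfies
\begin{equation}\label{e:Dem}
k\ph_t\le v_t+C,\qquad \int e^{2(v_t-k\ph_t)}\,\omega_0^m\le e^{2t}
\end{equation}
for all $t$ in an unbounded set, with $C$ independent of $t$.
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the Hilbert space of holomorphic $(m+2)$-forms $s$ on $V\times\D$ with
\[
\|s\|^2=\int_{V\times\D}|s\wedge\bar s|\,e^{-2k(\rho_0+\Phi)}(1+|x|^2)^{-m-3}<\infty ,
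\]
where $x=(x_q)$. Fix a point $w$ of the compact set $N\times\{|\tau|\le1/2\}$ with $\Phi(w)>-\infty$. We claim that there is $s\in\mathcal B$ with $|s(w)|=1$ and $\|s\|\le Ce^{-k\Phi(w)}$, where $C$ does not depend on $w$.

The Ohsawa--Takegoshi theorem provides such a form $s'$ on a coordinate ball of fixed size around $w$. Let $\chi$ be a cutoff function for this ball. Use H\"ormander's theorem to solve $\bar\partial s''=\bar\partial(\chi s')$, with the weight
\[
2k(\rho_0+\Phi)+(m+2)\log\bigl(|x-x(w)|^2+|\tau-\tau(w)|^2\bigr)+\log(1+|x|^2)+|\tau|^2 .
\]
Its complex Hessian dominates a fixed K\"ahler form. We solve on the Stein manifold $\{x_1\ne0\}\subset V\times\D$; the $L^2$ holomorphic form $s=\chi s'-s''$ then extends across $\{x_1=0\}$. The logarithmic pole forces $s''(w)=0$, and the $L^2$ estimate gives the claim.

The group $\T\times\Sph^1$ acts unitarily on $\mathcal B$. So $\mathcal B$ is the closed span of weight vectors $\vartheta\wedge\tau^j\d\tau$, where $j\ge0$ and $\vartheta$ is a holomorphic $(m+1)$-form on $V$ of some weight $\beta$. Integrability as $\rho_0\to+\infty$ forces $\beta(K)<k+(m+3)\max_q\chi_q(K)$. Hence the functions $\langle\vartheta,\zeta_l\rangle\in R$ have $K$-degree at most $k+c_0$, for a suitable $c_0$. In particular, the forms $\vartheta$ which occur span a finite dimensional space.

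This space is filtered by the increasing subspaces $\{\vartheta:\vartheta\wedge\tau^j\d\tau\in\mathcal B\}$. Choose an adapted basis of weight vectors $\vartheta_r$, and let $j_r$ be the least exponent for $\vartheta_r$. Every $s\in\mathcal B$ has the form $\sum_r\phi_r(\tau)\,\vartheta_r\wedge\tau^{j_r}\d\tau$ with $\phi_r$ holomorphic on $\D$. As $\Phi\le0$, the mean value inequality gives $|\phi_r|\le C\|s\|$ on $\{|\tau|\le1/2\}$.

Take for the $f_i$ the nonzero functions $\langle\vartheta_r,\zeta_l\rangle$, with exponents $j_r$. The claim gives the first inequality of \eqref{e:Dem} for almost every $t\ge1$. Since $\ph_t$ has zero Lelong numbers, the $f_i$ have no common zero. Finally, $\vartheta_r\wedge\tau^{j_r}\d\tau\in\mathcal B$ implies
\[
\int_0^\infty e^{-2t}\Bigl(\int e^{2(v_t-k\ph_t)}\,\omega_0^m\Bigr)\d t<\infty ,
\]
so the second inequality holds outside a set of finite measure.
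\end{proof}

\subsection{Equality of the thresholds}

\begin{Theorem}\label{t:threshold}
We have $\delta^\an=\delta^\alg$, and the infimum defining $\delta^\alg$ may be taken over test configurations with reduced central fibre.
\end{Theorem}
\begin{proof}
If $\bM-\delta\bJ_\T$ is bounded below, Proposition~\ref{p:slope} gives
\begin{equation}\label{e:easy}
\DF(\sV)\ge e(\sV)+\delta\,\|\sV\|\quad\text{for every }\sV .
\end{equation}
Hence $\delta^\alg\ge\delta^\an$. For the converse we may assume that $\delta^\an<\infty$, and we let $(\ph_t)$ be the ray of Lemma~\ref{l:ray} for $\delta=\delta^\an$. In this proof, constants $C$ are independent of both $t$ and $\eps$.

\emph{Step 1: the test configuration.} Let $\eps>0$ be the reciprocal of a large integer, and put
\[
k=\eps^{-2},\qquad \theta=1-(c+c_0+1)\eps,\qquad \sigma=\theta/k .
\]
Take $f_i$, $j_i$, $v_t$ from Lemma~\ref{l:Dem}. Then $\sigma\alpha_i(K)+\eps c\le\theta+c_0\eps^2+c\eps<1$. So Proposition~\ref{p:adjoint} applies to $u_t=\sigma v_t$, with error $\eps^2$, and gives $\sV$, $p$ and $(\psi_t)$.

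Let $t$ be large, depending on $\eps$, and such that \eqref{e:Dem} holds. Write $\ph=\ph_t$ and $\psi=\psi_t+2\eps^2t$. By \eqref{e:Dem} and Proposition~\ref{p:adjoint}(i),
\begin{equation}\label{e:order}
u_t\ge\theta\ph-\eps^2t,\qquad \psi\ge\theta\ph\ge\ph .
\end{equation}
Apply \eqref{e:Jensen} to $2(\psi_t-u_t)/\eps$ and to $2(v_t-k\ph)$. Proposition~\ref{p:adjoint}(ii) and \eqref{e:Dem} give
\[
\int(\psi_t-u_t)\,\omega_\ph^m\le\frac\eps2\bigl(\bH(\ph)+\eps^2t\bigr),\qquad
\int(u_t-\theta\ph)\,\omega_\ph^m\le\frac{\eps^2}2\bigl(\bH(\ph)+2t\bigr).
\]
Adding these, and using $\bH(\ph)\le Ct$ and \eqref{e:bounds}, we get
\begin{equation}\label{e:close}
\int(\psi-\theta\ph)\,\omega_\ph^m\le\frac\eps2\bH(\ph)+C\eps^2t,\qquad \int(\psi-\ph)\,\omega_\ph^m\le C\eps t .
\end{equation}

\emph{Step 2: the entropy.} By \eqref{e:E} and \eqref{e:bounds}, $s\mapsto\bE(s\ph)$ is a polynomial with coefficients $O(t)$. Its derivative at $s=1$ is $\int\ph\,\omega_\ph^m$. Taylor's formula and \eqref{e:concave} therefore give, for all $\phi\in\cE$ and $s\in[0,1]$,
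\begin{equation}\label{e:Taylor}
\bE(\phi)-\bE(s\ph)\le\int(\phi-s\ph)\,\omega_\ph^m+C(1-s)^2t .
\end{equation}
Using in turn Proposition~\ref{p:adjoint}(iii), \eqref{e:order}, \eqref{e:concave}, \eqref{e:Taylor} and \eqref{e:close}, we find
\begin{align*}
\frac\eps2\bH(\psi)&\le\int(\psi_t-u_t)\,\omega_\psi^m+\frac{\eps^3t}2\le\int(\psi-\theta\ph)\,\omega_\psi^m\le\bE(\psi)-\bE(\theta\ph)\\
&\le\int(\psi-\theta\ph)\,\omega_\ph^m+C\eps^2t\le\frac\eps2\bH(\ph)+C\eps^2t .
\end{align*}
Thus $\bH(\psi)\le\bH(\ph)+C\eps t$.

\emph{Step 3: the energies.} By \eqref{e:order}, \eqref{e:concave} and \eqref{e:close},
\begin{equation}\label{e:d1}
d_1(\ph,\psi)=\bE(\psi)-\bE(\ph)\le C\eps t .
\end{equation}
So $|\bE_\ext(\psi)-\bE_\ext(\ph)|\le C\eps t$. For the Ricci energy, take $s=1-\sqrt\eps$ and $\phi=s\psi$ in \eqref{e:Taylor}, to get $\bE(s\psi)-\bE(s\ph)\le C\eps t$. Since $\omega_{s\ph}=s\omega_\ph+(1-s)\omega_0$ and $\psi\ge\ph$, formula \eqref{e:E} gives
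\[
\bE(s\psi)-\bE(s\ph)\ge\frac{s^m(1-s)}{m+1}\sum_{j=0}^{m-1}\int(\psi-\ph)\,\omega_0\wedge\omega_\psi^j\wedge\omega_\ph^{m-1-j}.
\]
As $\pm\Ric_0\le C\omega_0$, it follows from \eqref{e:ERic} that $|\bE_\Ric(\psi)-\bE_\Ric(\ph)|\le C\sqrt\eps\,t$. Altogether,
\[
\bM(\psi_t)=\bM(\psi)\le\bM(\ph)+C\sqrt\eps\,t\le(\delta^\an+C\sqrt\eps)\,t .
\]

\emph{Step 4: the norm.} By \eqref{e:Jmono} and \eqref{e:d1}, $\bJ_\T(\psi)\ge t-1-C\eps t$. Since $u_t$ is bounded above independently of $t$, Proposition~\ref{p:adjoint}(ii) and Jensen's inequality give $\int\psi\,\omega_0^m\le C\eps t$. Hence $\sup\psi\le C\eps t$. As $\bE(\psi)\ge\bE(\ph)=-t$, we get $\bJ_\T(\psi)\le(1+C\eps)t$.

Now let $t\to\infty$. The central fibre of $\sV$ is reduced, so Proposition~\ref{p:slope} yields
\[
\frac{\DF(\sV)}p\le\delta^\an+C\sqrt\eps,\qquad \Bigl|\frac{\|\sV\|}p-1\Bigr|\le C\eps .
\]
Letting $\eps\to0$ proves the theorem.
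\end{proof}

\section{K-stability and existence of extremal Sasaki structures}

The regular Reeb field enters the properness theorem of \cite[\S4]{ACL} through the uniqueness of extremal potentials modulo $\T_\C$. The following refinement of \cite{vC} does without it.

\begin{lemma}\label{l:unique}
Any two extremal potentials in $\cH$ lie in the same $\tor$-orbit.
\end{lemma}
\begin{proof}
At an extremal $\ph$, the linearization of $\Scal(\omega_\ph)-\eta_\ph(K_\ext)$ is a nonzero multiple of the transversal Lichnerowicz operator. It is Fredholm from $\T$-invariant $C^{4,1/2}$ functions to $\T$-invariant $C^{0,1/2}$ functions. Its kernel consists of the $\T$-invariant transversal Killing potentials. These correspond to infinitesimal automorphisms of the Sasaki structure which commute with $\T$, so the kernel is $\eta_\ph(\tor)$ by maximality of $\T$.

By the implicit function theorem, the extremal potentials near $\ph$ lie in a submanifold of dimension $\dim\tor$. This submanifold contains a neighbourhood of $\ph$ in the orbit, which has the same dimension. So each orbit is open in the set of extremal potentials, for the $C^{4,1/2}$ topology. Since $\cH$ is separable in this topology, there are at most countably many such orbits.

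Each orbit is $d_1$-closed. Indeed, as in Step 1 of the proof of Proposition~\ref{p:slope}, $\bJ(Z\cdot\ph)=n_0(Z)+O(1)$. If $Z_j\cdot\ph$ converges, then $Z_j$ is bounded modulo $K$ by Lemma~\ref{l:norm}, and it is bounded because $\bE(Z_j\cdot\ph)$ is.

Now join two extremal potentials by a weak geodesic. By Theorem~\ref{t:HL}(iii) and (iv), all its points minimize $\bM$ and so are extremal. The orbits thus partition the parameter interval into countably many closed sets. By Sierpi\'nski's theorem, only one of these is nonempty.
\end{proof}

\begin{Theorem}\label{t:YTD}
The following are equivalent:
\begin{enumerate}
\item $(N,K,J^K)$ admits a compatible extremal Sasaki structure;
\item $\delta^\an>0$;
\item for some $\delta>0$, $\DF(\sV)\ge\delta\|\sV\|$ for all test configurations;
\item for some $\delta>0$, $\DF(\sV)\ge\delta\|\sV\|$ for all test configurations with reduced central fibre.
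\end{enumerate}
A compatible CSC structure exists if and only if \textup{(iii)} holds with $\DF^{\mathrm{CS}}$ in place of $\DF$.
\end{Theorem}
\begin{proof}
By \eqref{e:easy}, (ii) implies (iii), which implies (iv). By Theorem~\ref{t:threshold}, (iv) implies (ii).

Assume (ii) and take a minimizing sequence for $\bM$ in $\cH$. After acting by $\tor$, it has $\sup=0$ and bounded $\bJ$, hence bounded entropy by \eqref{e:bounds}. By Theorem~\ref{t:HL}(ii), a subsequence converges to a minimizer of $\bM$ on $\cE$. This is extremal by Theorem~\ref{t:HL}(iv), so (i) holds.

Assume (i), and choose $\rho_0$ so that $0\in\cH$ is extremal. Then $\bM\ge0$. If $\delta^\an\le0$, Lemma~\ref{l:ray} with $\delta=0$ gives minimizers $\ph_t$ with $\bJ_\T(\ph_t)\ge t-1$. By Theorem~\ref{t:HL}(iv) and Lemma~\ref{l:unique} they lie in the orbit of $0$, on which $\bJ_\T=0$. This contradiction proves (ii).

Finally, a CSC structure is an extremal structure with $K_\ext\in\R K$. On products $\DF^{\mathrm{CS}}$ is linear in $Z$, so it vanishes there if it is nonnegative. The last assertion now follows from Remark~\ref{r:ext}.
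\end{proof}

\begin{cor}\label{c:poly}
If $(N,K,J^K)$ admits a compatible extremal Sasaki structure, then $\DF(\sV)\ge0$ for every test configuration, with equality only for products.
\end{cor}
\begin{proof}
By Theorem~\ref{t:YTD}, \eqref{e:easy} holds for some $\delta>0$. So $\DF(\sV)\ge0$, and equality forces $e(\sV)=\|\sV\|=0$. Then $\sV_0$ is reduced by Proposition~\ref{p:slope}, and $\sV$ is a product by Lemma~\ref{l:norm}.
\end{proof}

\begin{rem}\label{r:Liu}
The converse of Corollary~\ref{c:poly} fails. Liu \cite[Theorem A]{Liu} has constructed a smooth K-polystable polarized fivefold $(M,L)$ with no extremal metric. Its cone has a regular Reeb field, vanishing Futaki invariant and no extremal Sasaki structure. For a test configuration $\sV$ of this cone, $\DF(\sV)-e(\sV)$ is twice the non-Archimedean Mabuchi functional \cite{BHJ} of the induced test configuration of $(M,L)$. It is therefore nonnegative, and vanishes only if a normalized base change is a product, in which case $\|\sV\|=0$. As in the last proof, $\DF(\sV)>0$ unless $\sV$ is a product. So uniformity cannot be omitted from Theorem~\ref{i:1}.
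\end{rem}

\begin{thebibliography}{99}
\bibitem{AC} V. Apostolov and D. M. J. Calderbank, \emph{The CR geometry of weighted extremal K\"ahler and Sasaki metrics}, Math. Ann. \textbf{379} (2021).
\bibitem{ACL} V. Apostolov, D. M. J. Calderbank and E. Legendre, \emph{Weighted K-stability of polarized varieties and extremality of Sasaki manifolds}, Adv. Math. \textbf{391} (2021); arXiv:2012.08628.
\bibitem{AJL} V. Apostolov, S. Jubert and A. Lahdili, \emph{Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics}, Geom. Topol. \textbf{27} (2023).
\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
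\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. \textbf{21} (2019).
\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.
\bibitem{BGS} C. Boyer, K. Galicki and S. Simanca, \emph{Canonical Sasakian metrics}, Comm. Math. Phys. \textbf{279} (2008).
\bibitem{BV} C. Boyer and C. van Coevering, \emph{Relative K-stability and extremal Sasaki metrics}, Math. Res. Lett. \textbf{25} (2018).
\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. \textbf{34} (2021).
\bibitem{CSz} T. Collins and G. Sz\'ekelyhidi, \emph{K-semistability for irregular Sasakian manifolds}, J. Differential Geom. \textbf{109} (2018).
\bibitem{CSz2} T. Collins and G. Sz\'ekelyhidi, \emph{Sasaki--Einstein metrics and K-stability}, Geom. Topol. \textbf{23} (2019).
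\bibitem{DaRu} T. Darvas and Y. Rubinstein, \emph{Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics}, J. Amer. Math. Soc. \textbf{30} (2017).
\bibitem{DZ1} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.
\bibitem{DZ2} T. Darvas and K. Zhang, \emph{Understanding entropy using Aubin--Yau deformations}, arXiv:2610.21198.
\bibitem{Dem} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem{FHX} Y. Fang, J. Han and M. Xia, \emph{The envelope property for unibranch projective varieties (with an appendix on the singular Yau--Tian--Donaldson conjecture)}, arXiv:2611.26301.
\bibitem{He1} W. He, \emph{Scalar curvature and properness on Sasaki manifolds}, arXiv:1802.03841.
\bibitem{He2} W. He, \emph{On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. \textbf{372} (2019).
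\bibitem{HL} W. He and J. Li, \emph{Geometric pluripotential theory on Sasaki manifolds}, J. Geom. Anal. \textbf{31} (2021); arXiv:1803.00687.
\bibitem{JP} S. Jubert and C.-M. Pan, \emph{Extremal Sasaki manifolds and weighted K-stability}, arXiv:2610.10216.
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{Lah} A. Lahdili, \emph{K\"ahler metrics with constant weighted scalar curvature and weighted K-stability}, Proc. London Math. Soc. \textbf{119} (2019).
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).
\bibitem{LX} C. Li and C. Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau--Tian--Donaldson conjecture}, arXiv:2608.19301.
\bibitem{RT} J. Ross and R. Thomas, \emph{Weighted projective embeddings, stability of orbifolds, and constant scalar curvature K\"ahler metrics}, J. Differential Geom. \textbf{88} (2011).
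\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\bibitem{vC} C. van Coevering, \emph{Monge--Amp\`ere operators, energy functionals, and uniqueness of Sasaki-extremal metrics}, arXiv:1511.09167.
\end{thebibliography}

\end{document}
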